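# Characters of simple affine vertex algebras at all noncritical levels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bezrukavnikov–Kac–Krylov and Krylov–Suzuki computed inverse Kazhdan–Lusztig multiplicities on the subregular cell. They deduced the character of the simple affine vertex algebra $L_k(\mathfrak g)$ at levels $k=-1,\dots,-b$, where $b\le 6$. We give a closed formula for this character for every simple $\mathfrak g$ and every noncritical $k$. More generally, in a block of arbitrary singularity above the critical level, we compute the characters of all simple quotients of Weyl modules that belong to the highest two-sided cell. The coefficients are branching multiplicities to the centralizer of a nilpotent element.

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra with roots $\Phi$, weight lattice $X$, Weyl group $W$ and sign character $\epsilon$. Long roots have squared length 2. For dominant $\lambda\in X$, let $V^k(\lambda)$ be the Weyl module over $\widehat{\mathfrak g}$ of level $k$, and let $L_k(\lambda)$ be its simple quotient. Thus $L_k(\mathfrak g)=L_k(0)$.

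Put $\kappa=k+h^\vee$. If $\kappa\notin\mathbb Q_{\ge0}$, then $V^k(0)$ is simple [GK]. We therefore assume $\kappa\in\mathbb Q_{>0}$. For $\mu\in X$ set
$$
E(\mu)=q^{\frac{|\mu|^2-|\rho|^2}{2\kappa}}\;
\frac{\sum_{u\in W}\epsilon(u)e^{u\mu}}{\sum_{u\in W}\epsilon(u)e^{u\rho}}\;
\prod_{j\ge1}\Big((1-q^j)^{\operatorname{rk}\mathfrak g}\prod_{\alpha\in\Phi}(1-q^je^\alpha)\Big)^{-1}.
$$
Then $\operatorname{ch}V^k(\lambda)=E(\lambda+\rho)$ and $E(u\mu)=\epsilon(u)E(\mu)$.

### 1.1. Previous results

Kashiwara and Tanisaki [KT] express $\operatorname{ch}L_k(\lambda)$ through infinitely many recursively defined inverse Kazhdan–Lusztig polynomials. Closed expressions for the coefficients were known in the following cases.

* Kac and Wakimoto treated admissible levels [KW1], and level $-1$ in types $A$ and $C$ [KW2].
* Bezrukavnikov, Kac and Krylov [BKK] treated the subregular cell in simply-laced types, and Krylov and Suzuki [KS] in the other types. This gives $L_k(\mathfrak g)$ for $k=-1,\dots,-b$, where $b$ is the largest coefficient of $\theta^\vee$. Jin [J] studies further subregular modules in type $D$ at level $-1$.

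In all these cases the stabilizer of the highest weight in the affine Weyl group has order at most 2.

For arbitrary levels, Jiang, Song and Wu [JSW] recently determined the generators of the maximal ideal of $V^k(0)$, which are governed by leading Kazhdan–Lusztig coefficients. They also showed that $L_k(\mathfrak g)$ belongs to the cell called $\mathbf c$ below; see [SYZ] for related conjectures. To my knowledge, no closed character formula for general $\mathfrak g$ and $k$ was known.

### 1.2. Blocks and top modules

Let $\ell_\alpha$ be the numerator of $2\kappa/(\alpha,\alpha)$. Then $R=\{\ell_\alpha\alpha:\alpha\in\Phi\}$ is a multiple of $\Phi^\vee$ or of $\Phi$. Let $G$ be the adjoint group with root system $R$, maximal torus $T$ and character lattice $Y=\mathbb ZR$. Put $W_a=W\ltimes Y$.

Fix a coset $\Xi\in X/Y$, and let
$$R_0=\{\beta\in R:\langle\mu,\beta^\vee\rangle\in\mathbb Z\text{ for }\mu\in\Xi\}.$$
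Write $W_0$ for its Weyl group, $\rho_0$ for its Weyl vector, and $n=|R_0^+|$. Let $\Xi^+$ be the set of strictly $R_0$-dominant elements of $\Xi$.

Let $\xi$ be the point of $W\Xi$ in the closed fundamental alcove of $W_a$. Its stabilizer is a standard parabolic subgroup $W_J\cong W_0$, with longest element $w_J$. Let $\Omega$ be the set of $w\in W_a$ that are shortest in $Ww$ and longest in $wW_J$. The map $w\mapsto w\xi$ is a bijection from $\Omega$ to the strictly dominant points of $W\Xi$.

Let $\mathbf c$ be the two-sided cell of $w_J$. Every element of $\Omega$ is $\le_{LR}w_J$. Put $\Gamma=\Omega\cap\mathbf c$, and call the modules $L_k(w\xi-\rho)$, $w\in\Gamma$, the **top modules** of $\Xi$.

### 1.3. The group $K$ and the characters $\chi_\mu$

Let $L\supset T$ be the Levi subgroup with roots $R\cap\mathbb QR_0$, and let $P=LU$ be any parabolic subgroup with Levi factor $L$.

**The case where $R_0$ is the root system of $L$.** Take $e$ in the dense $P$-orbit of $\mathfrak u$, and let $K$ be a maximal compact subgroup of its stabilizer $P_e$. Projection embeds $K$ in $L$. Let $\chi_\mu$ be the irreducible character with highest weight $\mu-\rho_0$ of a finite cover of $L$.

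**The general case.** Define a nilpotent $e_0\in\mathfrak l$ on each simple factor as follows. If $R_0$ contains all roots of the factor, take $0$. Otherwise use the table. It lists all the remaining possibilities, which arise by deleting a node from the extended diagram of the dual root system.

| Factor | $R_0\mapsto$ orbit of $e_0$ |
|---|---|
| $B_{a+b}$, $a\ge b\ge1$ | $B_aB_b\mapsto(2^{2b},1^{2a-2b+1})$ |
| $D_{a+b}$, $a\ge b\ge2$ | $D_aD_b\mapsto(3,2^{2b-2},1^{2a-2b+1})$ |
| $C_{a+b}$, $b>a\ge0$, $b\ge2$ | $C_aD_b\mapsto(2^{2a+1},1^{2b-2a-2})$ |
| $(*)$ $C_{a+b}$, $a\ge b\ge2$ | $C_aD_b\mapsto(2^{2b},1^{2a-2b})$ |
| $G_2$ | $A_2\mapsto A_1$; $A_1^2\mapsto\tilde A_1$ |
| $F_4$ | $C_4\mapsto A_1$; $B_3A_1\mapsto A_1+\tilde A_1$; $A_3A_1\mapsto A_2+\tilde A_1$; $A_2^2\mapsto\tilde A_2+A_1$ |
| $E_6$ | $A_5A_1\mapsto3A_1$; $A_2^3\mapsto2A_2+A_1$ |
| $E_7$ | $D_6A_1\mapsto(3A_1)'$; $A_7\mapsto4A_1$; $A_5A_2\mapsto2A_2+A_1$; $A_3^2A_1\mapsto A_3+A_2+A_1$ |
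| $E_8$ | $E_7A_1\mapsto3A_1$; $D_8\mapsto4A_1$; $E_6A_2\mapsto2A_2+A_1$; $A_8\mapsto2A_2+2A_1$; $A_7A_1\mapsto A_3+A_2+A_1$; $D_5A_3\mapsto2A_3$; $A_4^2\mapsto A_4+A_3$; $A_5A_2A_1\mapsto A_5+A_1$ |

These are the orbits whose Springer representation is the $j$-induction of the sign character of $W_0$; see [S]. Their codimension in the nilpotent cone is $|R_0|$. We use two further properties, read from the classification [CM]. Each listed orbit is regular in a Levi subalgebra. Its centralizer in the adjoint group is connected, except in case $(*)$, where it has two components.

Choose a Levi subgroup $T\subset M\subset L$ with $R_M\cap R_0=\emptyset$ whose regular nilpotents lie in this orbit, and take $e_0$ regular in $\mathfrak m$. Let $F$ be the centralizer in $L$ of an $\mathfrak{sl}_2$-triple for $e_0$ in $\mathfrak m$. Then $S=Z(M)^\circ$ is a maximal torus of $F$. The nonzero weights of $S$ on the centralizer $\mathfrak l_{e_0}$, counted with multiplicity, have the form $\pm\gamma_1,\dots,\pm\gamma_n$. For $\mu\in\Xi$ put
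$$
A_\mu=\sum_{u\in W_0}\epsilon(u)t^{u\mu},\qquad
D=\prod_{i=1}^n(t^{\gamma_i/2}-t^{-\gamma_i/2}),\qquad
\chi_\mu=\frac{A_\mu|_S}{D}.
$$

**Proposition 1.** *Such an $M$ exists. The $\chi_\mu$ are virtual characters of a finite central cover $\tilde F$ of $F^\circ$. The kernel of the cover acts on all of them by one character $\psi$. For $\mu\in\Xi^+$ we have $\chi_\mu(1)\neq0$.*

Take a generic $e\in e_0+\mathfrak u$. Let $Q$ be the preimage of $Z_L(e_0)^\circ$ under $P_e\to Z_L(e_0)$; it has finite index in $G_e$. Let $K$ be a maximal compact subgroup of $Q$. Projection embeds $K$ in $F^\circ$. Write $\tilde K$ for its preimage in $\tilde F$.

When $e_0=0$, we have $M=S=T$ and $F=L$, and this reduces to the first case by Weyl's character formula.

### 1.4. Results

**Theorem A.** *For every simple $\mathfrak g$ and every $\kappa\in\mathbb Q_{>0}$, with the data attached to $\Xi=\rho+Y$,*
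$$
\boxed{\ \operatorname{ch}L_k(\mathfrak g)=\sum_{\mu\in\Xi^+}\Big(\int_K\chi_\mu\overline{\chi_\rho}\Big)E(\mu)\ }
$$
*where the Haar measure has mass one.*

**Theorem B.** *For every $\Xi$, the top modules are in bijection with the irreducible representations $\sigma$ of $\tilde K$ on which $\ker(\tilde K\to K)$ acts by $\psi$. The module attached to $\sigma$ has character*
$$\pm\sum_{\mu\in\Xi^+}[\chi_\mu|_{\tilde K}:\sigma]\;E(\mu).$$

The sign and the highest weight are read off from the lowest power of $q$.

The case $n=0$ recovers the Weyl–Kac and Kac–Wakimoto formulas. The case $n=1$ covers the singular weights in [BKK] and [KS], and also determines their formulas for regular weights (Remark 3). The new range is $n\ge2$. For $E_8$, for example, the integer levels $-1,\dots,-6$ are extended to $-1,\dots,-29$. No claim is made about modules in lower cells.

The use of equivariant $K$-theory for this problem comes from [BKK]. Unlike [BKK] and [KS], we do not construct simple sheaves. We compute the Gram matrix of the unknown coefficients, and recover them from the fact that $\mathbb Z^m$ has only one orthonormal basis up to signs and order. The definition of $\chi_\mu$ was suggested by the relation between Harish-Chandra bimodules and finite $W$-algebras [Lo], which the proofs do not use.

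## 2. Kazhdan–Lusztig coefficients

Let $C_w=\sum_yP_{y,w}(1)\,y$ be the Kazhdan–Lusztig basis of $\mathbb Z[W_a]$. The inverse polynomials satisfy $y=\sum_w\epsilon(wy)Q_{w,y}(1)C_w$. For $\mu=y\xi$ define integers $a_w(\mu)$ by
$$
yC_{w_J}=\sum_wa_w(\mu)C_w,\qquad\text{so that}\qquad
a_w(y\xi)=\sum_{u\in W_J}\epsilon(wyu)Q_{w,yu}(1).\tag{1}
$$
Only elements $w$ that are longest in $wW_J$ occur.

For a simple reflection $s\in W$, the space $(1+s)\mathbb Z[W_a]$ is spanned by the $C_x$ with $sx<x$. Hence $a_w(u\mu)=\epsilon(u)a_w(\mu)$ for $w\in\Omega$ and $u\in W$.

Point stabilizers in $W_a$ are generated by reflections, so the stabilizer of $\Xi$ in $W$ is $W_0$. Thus $\Xi^+$ is a set of representatives for the regular $W$-orbits in $W_a\xi$. The matrix $(a_w(w'\xi))_{w,w'\in\Omega}$ is unitriangular for the Bruhat order. It follows that
$$
\mathbf a:\mathbb Z\Xi^+\longrightarrow\mathbb Z\Gamma,\qquad
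\mu\longmapsto\sum_{w\in\Gamma}a_w(\mu)\,w\qquad\text{is surjective.}\tag{2}
$$
Here $\mathbb Z\Xi^+$ and $\mathbb Z\Gamma$ are the free abelian groups on these sets. All of this makes sense for any coset $\Xi$ of $Y$ in $Y\otimes\mathbb Q$.

**Lemma 2.** *For $\Xi\subset X$ and $w\in\Omega$,*
$$\operatorname{ch}L_k(w\xi-\rho)=\sum_{\mu\in\Xi^+}a_w(\mu)E(\mu).$$

*Proof.* A real root $\alpha+j\delta$ is integral exactly when $2j\kappa/(\alpha,\alpha)$ is an integer, and these integers form $\ell_\alpha\mathbb Z$. So the integral Weyl group acts on the finite parts of $\hat\rho$-shifted weights as $W_a$. Dominant weights correspond to the closed fundamental alcove.

By [KT, Theorem 1.1], for $w$ longest in $wW_J$ the character is $\sum_y\epsilon(wy)Q_{w,y}(1)\operatorname{ch}M(y\xi-\rho)$, where $M(\cdot)$ denotes a Verma module. Group the terms first by cosets $yW_J$ and then by $W$-orbits. ∎

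**Remark 3.** A subregular $w$ has a unique right descent $s$, and $Q_{w,y}=Q_{w,ys'}$ for simple $s'\ne s$. For $J=\{s\}$, formula (1) gives the differences $Q_{w,y}(1)-Q_{w,ys}(1)$. Summing along a word for $y$ recovers $Q_{w,y}(1)$. This is the number $\mathbf m_{w^{-1}}^{y^{-1}}$ of [BKK, KS].

## 3. The Gram matrix

Let $H$ be a connected reductive group with maximal torus $T$, Weyl group $W_H$ and nilpotent cone $\mathcal N_H$. For $\gamma\in X^*(T)$, let $I(\gamma)\in K^H(\mathcal N_H)$ be the direct image of the line bundle of weight $\gamma$ on the Springer resolution. It depends only on the orbit $W_H\gamma$, and these classes form a basis. Their $H\times\mathbb C^\times$-equivariant versions span $K^{H\times\mathbb C^\times}(\mathcal N_H)$ over $\mathbb Z[v^{\pm1}]$ [O, §2].

A second basis consists of the simple perverse coherent sheaves $IC(\mathbb O,\tau)$. Such a sheaf is supported on $\overline{\mathbb O}$ and restricts on $\mathbb O$ to the irreducible bundle $\tau$, placed in degree $\frac12\operatorname{codim}\mathbb O$. In particular $K^H(\overline{\mathbb O})$ embeds in $K^H(\mathcal N_H)$.

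For a class $B$ supported on $\overline{\mathbb O}$ and a point $e\in\mathbb O$, we write $B_e$ for its restriction to $\mathbb O$, regarded as a virtual representation of $H_e$.

We use the following results for simple $H$ and the extended affine Weyl group $W_H\ltimes X^*(T)$.

**(F1)** [L1, Theorem 4.8 and §6]. Two-sided cells $\mathbf c$ correspond to nilpotent orbits $\mathbb O_{\mathbf c}$, and $\operatorname{codim}\mathbb O_{\mathbf c}=2a(\mathbf c)$, where $a$ is Lusztig's function. The cell of $w_J$ has $a=\ell(w_J)$. The Springer representation of its orbit is the $j$-induction of the sign character of $W_J$.

**(F2)** [LX]. The elements $w\in\mathbf c$ that are shortest in $W_Hw$ form a single right cell. Let $d_{\mathbf c}$ be its distinguished involution.

**(F3)** [B, Corollary 1, Theorem 4, Proposition 1]. Define a linear map $\Psi$ on the group ring by $\Psi(t_\gamma u)=\epsilon(u)I(\gamma)$, where $t_\gamma$ is a translation and $u\in W_H$. Then $\Psi(C_w)=0$ unless $w$ is shortest in $W_HwW_H$. The remaining classes $\epsilon(w)\Psi(C_w)$ are exactly the $IC$ basis. Elements of $\mathbf c$ give sheaves attached to $\mathbb O_{\mathbf c}$, and $d_{\mathbf c}$ gives $IC(\mathbb O_{\mathbf c},1)$. The order on cells is the closure order on orbits.

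Changing the sign convention for line bundles applies a Chevalley involution and does not affect these statements.

For a coset $\Xi$ of $X^*(T)$ in $X^*(T)\otimes\mathbb Q$, define $R_0$ and $W_0$ as before. For $\mu,\nu\in\Xi$ put
$$B^H_{\mu,\nu}=\sum_{u\in W_0}\epsilon(u)\,I(\mu-u\nu).$$

**Proposition 4.**

(a) *The class $B^H_{\mu,\nu}$ is supported on the closure of the orbit $\mathbb O_{\mathbf c}$ with Springer representation $j_{W_0}^{W_H}(\epsilon)$.*

(b) *If $H$ is simple and adjoint and $e\in\mathbb O_{\mathbf c}$, then $\Gamma\ne\emptyset$ and*
$$\sum_{w\in\Gamma}a_w(\mu)a_w(\nu)=[(B^H_{\mu,\nu})_e:1].$$

*Proof.* (a) After a central isogeny, $H$ is a product of a torus and simple groups, and the class is an external product. So we may assume $H$ simple.

Both assertions are unchanged when $\Xi,\mu,\nu$ are conjugated by one element of $W_H$, so we may assume $\xi\in\Xi$. Then $C_{w_J}=\sum_{u\in W_0}t_{\xi-u\xi}u$, and
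$$
Z:=t_{\mu-\xi}\,C_{w_J}\,t_{\xi-\nu}=\sum_{u\in W_0}t_{\mu-u\nu}\,u
$$
satisfies $\Psi(Z)=B^H_{\mu,\nu}$. The element $Z$ lies in the two-sided ideal spanned by the $C_x$ with $x\le_{LR}w_J$. Now apply (F1) and (F3).

(b) Write $d=d_{\mathbf c}$. A left cell and a right cell in the same two-sided cell always meet [L2, Proposition 18.4]. Applied to the left cell of $w_J$ and the right cell of $d$, this gives $\Gamma\ne\emptyset$.

Since $\ell(d)\equiv a(d)=n\pmod2$, (F3) shows that $[(B^H_{\mu,\nu})_e:1]$ is the coefficient of $C_d$ in $Z$. From $C_{w_J}^2=|W_J|C_{w_J}$ and (1) we get
$$|W_J|\,Z=\sum_{w,w'}a_w(\mu)a_{w'}(\nu)\,C_wC_{w'^{-1}}.\tag{3}$$

Let $h(v)$ be the structure constant $h_{w,w'^{-1},d}$ of the generic Hecke algebra $\mathcal H$. In $\mathcal H$ we have
$$C_w\in\mathcal HC_{w_J},\qquad C_{w'^{-1}}\in C_{w_J}\mathcal H,\qquad C_{w_J}^2=\pi_JC_{w_J},$$
where $\pi_J=\sum_{u\in W_J}v^{2\ell(u)-n}=v^{-n}+\dots+v^n$. Hence $\pi_J$ divides $h$.

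Since $a(d)=n$, all exponents of $h$ lie in $[-n,n]$. Therefore $h=\gamma_{w,w'^{-1},d}\,\pi_J$, where $\gamma_{w,w'^{-1},d}$ is the coefficient of $v^n$ in $h$.

By properties P2, P5, P8 and P13 of [L2, §§14–15], this coefficient is 1 if $w=w'\sim_Rd$, and 0 otherwise. By (F2), for the $w$ occurring in (3), the condition $w\sim_Rd$ means $w\in\Gamma$. Put $v=1$ and divide (3) by $|W_J|$. ∎

## 4. Computing fibres

**Lemma 5 (induction).** *Let $B=\sum c_\gamma I(\gamma)\in K^L(\mathcal N_L)$ be supported on $\overline{Le_0}$. Let $B'\in K^G(\mathcal N_G)$ be given by the same sum. Then $B'$ is supported on $\overline{Ge}$, and*
$$B'_e=\operatorname{Ind}_{P_e}^{G_e}\big(B_{e_0}|_{P_e}\big).$$
*Moreover $P_e\to\pi_0(Z_L(e_0))$ is surjective.*

*Proof.* The Springer resolution factors through $G\times^P(\mathcal N_L+\mathfrak u)$. By flat base change, $B'$ is obtained by pulling $B$ back to $\mathcal N_L+\mathfrak u$, extending it equivariantly to this variety, and pushing forward.

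So $B'$ comes from the irreducible variety $G\times^P(\overline{Le_0}+\mathfrak u)$. This variety maps onto $\overline{Ge}$ and has the same dimension [LS]. Every orbit above $Ge$ is therefore dense, so the preimage of $Ge$ is the single orbit $G/P_e$. This gives the formula.

It also follows that the $Z_L(e_0)U$-orbit of $e$ is open in the affine space $e_0+\mathfrak u$, and hence irreducible. The identity component of $Z_L(e_0)U$ thus acts transitively on it, which proves the last claim. ∎

**Lemma 6 (traces).** *Let $B=\sum c_\gamma I(\gamma)\in K^L(\mathcal N_L)$ be supported on $\overline{Le_0}$. Suppose $s\in T$ fixes an $\mathfrak{sl}_2$-triple $(e_0,h,f)$ and that $e_0$ is regular in $\mathfrak l^s$. Let $W_s$ be the Weyl group of $\mathfrak l^s$. Then*
$$
\operatorname{tr}(s,B_{e_0})\,\det(1-s\mid\mathfrak l_{e_0}/\mathfrak l_{e_0}^s)
=\frac1{|W_s|}\sum_{x\in W_L}\sum_\gamma c_\gamma\,s^{x\gamma}.
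$$

*Proof.* We may assume $h\in\operatorname{Lie}T$. Let $v\in\mathbb C^\times$ act on $\mathfrak l$ by $v^{-2}$.

On each nilpotent orbit, the reductive stabilizer in $L\times\mathbb C^\times$ is the product of the one in $L$ with $\mathbb C^\times$. Lifting orbit by orbit, we obtain an $L\times\mathbb C^\times$-equivariant lift $\tilde B$ of $B$ supported on $\overline{Le_0}$. It is a $\mathbb Z[v^{\pm1}]$-combination of the equivariant classes $I(\gamma)$.

Push forward to the vector space $\mathfrak l$, whose equivariant $K$-group is the representation ring of $L\times\mathbb C^\times$. Put $r=\dim T$. By the Koszul resolution and Weyl's formula, $I(\gamma)$ maps to
$$
(1-v^2)^r\sum_{x\in W_L}x\Big(t^\gamma\prod_{\beta\in R_L^+}\frac{1-v^2t^\beta}{1-t^\beta}\Big).
$$
The sum is a Laurent polynomial in $t$ and $v$. So $\tilde B$ maps to $(1-v^2)^rb(t,v)$, where $b$ is a Laurent polynomial with $b(t,1)=\sum_{x,\gamma}c_\gamma t^{x\gamma}$.

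The element $g_v=(sv^h,v)$ fixes $e_0$. Evaluating at $g_v$ computes its trace on the derived fibre at $e_0$. Near $e_0$ the support is smooth, with conormal space $\mathfrak l_{e_0}$. Hence
$$
(1-v^2)^r\,b(sv^h,v)=\operatorname{tr}(g_v,\tilde B_{e_0})\,\det(1-v^2sv^h\mid\mathfrak l_{e_0}).
$$
Since $e_0$ is regular in $\mathfrak l^s$, the subspace $\mathfrak l^s_{e_0}$ contributes $\prod_{i=1}^r(1-v^{2d_i})$ to the determinant, where the $d_i$ are the degrees of $W_s$. Divide by $(1-v^2)^r$, let $v\to1$, and use $\prod d_i=|W_s|$. ∎

## 5. Factorization of the fibre

By Proposition 4(a), $\Theta_{\mu,\nu}=(B^L_{\mu,\nu})_{e_0}$ is a well-defined virtual character of $F$. We prove Proposition 1 together with the identity
$$\Theta_{\mu,\nu}=\operatorname{Ind}_{F^\circ}^F(\chi_\mu\overline{\chi_\nu}).\tag{4}$$
The bar sends $t^\gamma$ to $t^{-\gamma}$; on compact subgroups it is complex conjugation.

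**Step 1: restriction to $S$.** Begin with any Levi subgroup $M\supset T$ in which a conjugate of $e_0$ is regular, and replace $e_0$ by that conjugate. Let $\mathcal X$ be the set of double cosets $W_0xW_M\subset W_L$ with $xR_M\cap R_0=\emptyset$.

For such $x$, the group $W_0\cap xW_Mx^{-1}$ is trivial, because it is a point stabilizer in $W_0$ containing no reflection. For every other $x$, the restriction of $x^{-1}A_\mu$ to $S$ vanishes.

Put $\chi^x_\mu=(x^{-1}A_\mu)|_S/D$. For generic $s\in S$, Lemma 6 applies with $W_s=W_M$, and its determinant is $D\overline D$. It gives
$$\Theta_{\mu,\nu}|_S=\sum_{x\in\mathcal X}\chi_\mu^x\,\overline{\chi_\nu^x}.\tag{5}$$

**Step 2: polynomiality.** Pass to a finite cover of $S$ on which all exponents are characters. By (5) with $\mu=\nu$, each $\chi^x_\mu$ is bounded on the compact torus.

Each component of the divisor of $D$ is a torsion translate of a subtorus, and its compact points are Zariski dense in it. So $\chi^x_\mu$ has no pole and is a Laurent polynomial. Its coefficients are integers by Gauss's lemma. For fixed $x$, its exponents lie in a single coset of $X^*(S)$, independent of $\mu$.

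Both $(x^{-1}A_\mu)|_S$ and $D$ have their initial Taylor terms at the identity in degree $n$. Weyl's dimension formula gives
$$\chi^x_\mu(1)=c_x\prod_{\beta\in R_0^+}\langle\mu,\beta^\vee\rangle,\tag{6}$$
with $c_x\ne0$ independent of $\mu$.

**Step 3: reduction to simple factors.** An element of $N_F(S)$ acts on $S$ as some $y\in W_L$ normalizing $W_M$. It acts on $\mathcal X$ by $x\mapsto xy$. It suffices to prove the following.

1. $\mathcal X$ is nonempty, and $N_F(S)$ acts transitively on it with stabilizer $N_{F^\circ}(S)$.
2. Each $\chi_\mu^x$ is invariant under the Weyl group $W_F$ of $F^\circ$, and its exponents are integral on the coroots of $F^\circ$.
3. $\Theta_{\mu,\nu}$ vanishes outside $F^\circ$.

Indeed, claim 1 lets us conjugate $M$ so that $1\in\mathcal X$. Claim 2 and Step 2 then give Proposition 1, and the three claims turn (5) into (4).

The centre of $L$ is connected because $G$ is adjoint. So $F/F^\circ$ is the product of the component groups in the adjoint simple factors. The set $\mathcal X$ and the functions $\chi^x_\mu$, $\Theta_{\mu,\nu}$ are also products over the simple factors, up to a character of the centre. We may therefore treat one factor at a time. Claims 1 and 2 involve at most one weight $\mu$, so for them we may take that factor to be adjoint.

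**Step 4: connected $F$.** Let $L$ be simple and adjoint, not in case $(*)$. Claim 3 is vacuous. Extend $\mu\mapsto\chi^x_\mu$ linearly to $\phi\in\mathbb Z\Xi^+$, and let $\Delta$ be the Weyl denominator of $F$. Proposition 4(b) for $L$, formula (5) and Weyl's integration formula give
$$
\|\mathbf a(\phi)\|^2=\frac1{|W_F|}\sum_{x\in\mathcal X}\|\chi^x_\phi\Delta\|^2.\tag{7}
$$
Each squared norm here is the sum of the squares of the coefficients.

Since $\Gamma\ne\emptyset$, (2) and (7) show that $\mathcal X\neq\emptyset$. By (7), the nonzero functional $\phi\mapsto\chi^x_\phi(1)$ factors through $\mathbf a$. By (2), there is therefore a $\phi$ with $\|\mathbf a(\phi)\|=1$ on which it does not vanish. By (6), $\chi^x_\phi\ne0$ for *every* $x\in\mathcal X$.

The Newton polytope of $\chi^x_\phi\Delta$ has that of $\Delta$ as a Minkowski summand, so it has at least $|W_F|$ vertices. Thus $\|\chi^x_\phi\Delta\|^2\ge|W_F|$ for each $x$. Now (7) forces $|\mathcal X|=1$, which is claim 1. Conjugate so that $x=1$.

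By this uniqueness, each element of $W_F$ acts on $S$ as an element of $W_0$. It multiplies $A_\mu|_S$ and $D$ by signs. It therefore fixes $\chi_\mu$, since $\chi_\mu(1)\ne0$ for $\mu\in\Xi^+$.

So $\chi_\phi\Delta$ is anti-invariant with squared norm $|W_F|$. It must equal $\pm\sum_{w\in W_F}\epsilon(w)t^{w\lambda}$ for a regular $\lambda$. It is divisible by $1-t^\beta$ for each root $\beta$ of $F$, so its coefficients along $\lambda+\mathbb Z\beta$ sum to zero. The only points of $W_F\lambda$ on the line $\lambda+\mathbb R\beta$ are $\lambda$ and $s_\beta\lambda$. Hence $\langle\lambda,\beta^\vee\rangle\in\mathbb Z$. The exponents of all the $\chi_\mu$ lie in one coset of $X^*(S)$, so claim 2 follows.

**Step 5: case $(*)$.** Work in $Sp_{2a+2b}$. The weight $\mu$ has $a$ integer coordinates and $b$ coordinates in $\frac12+\mathbb Z$. Here $F=O_{2b}\times Sp_{2a-2b}$ and $M=GL_2^b\times GL_1^{a-b}$.

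Disjointness from $R_0$ means that each $GL_2$ has one coordinate in $C_a$ and one in $D_b$. So $\mathcal X$ has two elements, represented by the embeddings
$$(z_1,\dots,z_b,\,y_1,\dots,y_{a-b}\mid z_1,\dots,z_{b-1},z_b^{\pm1})$$
of $S$. They are exchanged by the second component of $O_{2b}$. This is claim 1.

As an $F$-module,
$$\mathfrak l_{e_0}=\operatorname{Sym}^2(\mathbb C^{2b}\oplus\mathbb C^{2a-2b})\oplus\Lambda^2\mathbb C^{2b}.$$
So $D$ is, up to sign, the restriction of the Weyl denominator of $C_aD_b$. Hence $\pm\chi^x_\mu$ is the restriction of a character of $Sp_{2a}\times Spin_{2b}$ along one of the displayed embeddings. This gives claim 2.

A generic element of $F\setminus F^\circ$ is conjugate to
$$s=(1,-1,z_1,z_1,\dots,z_{b-1},z_{b-1},y_1,\dots,y_{a-b}).$$
Its centralizer is $Sp_2^2\times GL_2^{b-1}\times GL_1^{a-b}$, and $e_0$ is regular there. By Lemma 6, it suffices to show that $A_\mu$ vanishes at every Weyl conjugate of $s$.

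If a coordinate $\pm1$ lies in the $C_a$ part, the $C_a$ alternant vanishes. Otherwise both lie in the $D_b$ part, whose alternant is
$$\tfrac12\det(t_i^{\mu_j}+t_i^{-\mu_j})+\tfrac12\det(t_i^{\mu_j}-t_i^{-\mu_j}),\qquad\mu_j\in\tfrac12+\mathbb Z.$$
The coordinate $-1$ kills the first determinant, and the coordinate $1$ kills the second. This proves claim 3, and completes the proof of Proposition 1 and (4). ∎

## 6. Proofs of the theorems

Lemma 5, identity (4) and Mackey's formula give
$$(B^G_{\mu,\nu})_e=\operatorname{Ind}_Q^{G_e}(\chi_\mu\overline{\chi_\nu}).$$
For $\mu,\nu\in\Xi^+$ this has nonzero dimension, so $Ge\subset\overline{\mathbb O}_{\mathbf c}$ by Proposition 4(a). Induction of orbits preserves codimension, so both orbits have codimension $2n$. Hence $Ge=\mathbb O_{\mathbf c}$.

Proposition 4(b) and Frobenius reciprocity now yield
$$\sum_{w\in\Gamma}a_w(\mu)a_w(\nu)=\int_K\chi_\mu\overline{\chi_\nu}.\tag{8}$$

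**Proof of Theorem A.** Let $w^0\in\Omega$ satisfy $w^0\xi=\rho$. For dominant $\lambda\ne0$ we have $|\lambda+\rho|>|\rho|$. Comparing coefficients of $q^0$ in Lemma 2 therefore gives $a_w(\rho)=\delta_{w,w^0}$ for $w\in\Omega$.

For $\mu=\nu=\rho$, the right side of (8) is positive, since $\chi_\rho(1)\ne0$. So $w^0\in\Gamma$. Taking $\nu=\rho$ in (8) now gives $a_{w^0}(\mu)=\int_K\chi_\mu\overline{\chi_\rho}$. Apply Lemma 2. ∎

**Proof of Theorem B.** Let $\mathcal R$ be the lattice of virtual characters of $\tilde K$ on which $\ker(\tilde K\to K)$ acts by $\psi$. By (2), (8) and positive definiteness, the map $\mu\mapsto\chi_\mu|_{\tilde K}$ factors as
$$\mathbb Z\Xi^+\xrightarrow{\ \mathbf a\ }\mathbb Z\Gamma\xrightarrow{\ \iota\ }\mathcal R,$$
with $\iota$ an isometric embedding.

A virtual character of norm one is plus or minus an irreducible character. So $\iota(w)=\eta_w\sigma_w$, with signs $\eta_w$ and pairwise distinct irreducibles $\sigma_w$. Therefore
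$$a_w(\mu)=\eta_w\,[\chi_\mu|_{\tilde K}:\sigma_w],$$
and Lemma 2 gives the character formula.

It remains to show that every irreducible $\sigma\in\mathcal R$ is some $\sigma_w$. For a representation $V$ of $L$ we have $\operatorname{ch}V\cdot A_\mu=\sum_\gamma\dim V_\gamma\,A_{\mu+\gamma}$. So the span of the $\sigma_w$ is stable under tensoring with $V$.

Fix $w\in\Gamma$. The representation $\sigma\otimes\sigma_w^*$ descends to $K$. Since $K$ is a compact subgroup of $L$, it shares a constituent with some $V|_K$. Then $\sigma$ occurs in $V\otimes\sigma_w$, and so it is one of the $\sigma_{w'}$. ∎

**Corollary 7.** *There are finitely many top modules if and only if $e$ is distinguished. In that case each $a_w$, $w\in\Gamma$, is a quasi-polynomial on $\Xi$ of degree at most $n$, with period dividing the exponent of $K$.*

*Proof.* The group $K$ is finite exactly when $e$ is distinguished, so the first claim follows from Theorem B.

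Each $g\in\tilde K$ is conjugate in $\tilde F$ to an element $s$ above $S$. The denominator $D$ vanishes at $s$ to some order $m\le n$. By l'Hôpital's rule in a generic direction $h$, the value $\chi_\mu(s)$ is a constant multiple of $\sum_{u\in W_0}\epsilon(u)\langle u\mu,h\rangle^ms^{u\mu}$. Multiply by $\overline{\sigma_w(g)}$ and average over $\tilde K$. ∎

The appendix of [KS] proves quasi-polynomiality of the individual numbers $Q_{w,y}(1)$, assuming that all orbits above $e$ are also distinguished. Corollary 7 shows that the character coefficients (1) of top modules do not need that assumption.

## 7. Examples

Throughout, $p$ is the numerator of $\kappa$.

**7.1. Type $A$, all levels.** Let $\mathfrak g=\mathfrak{sl}_m$ and $m=ap+b$ with $0\le b<p$. The group $L$ is $GL_{a+1}^b\times GL_a^{p-b}$ modulo scalars, and $e$ has Jordan type $(p^a,b)$. Take $P$ to be the stabilizer of the flag $(\ker e^j)_j$, so that $P_e=G_e$.

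For $\gamma\in\mathbb Z^m$ put $\gamma^{(j)}=(\gamma_j,\gamma_{j+p},\dots)$. Then
$$
\operatorname{ch}L_k(\mathfrak{sl}_m)=\sum_\gamma\dim\big(V_{\gamma^{(1)}}\otimes\dots\otimes V_{\gamma^{(p)}}\big)^{GL_a}\;E(\rho+p\gamma).
$$
The sum runs over $\gamma$ with coordinate sum zero and every $\gamma^{(j)}$ weakly decreasing. Each $V_{\gamma^{(j)}}$ is the corresponding irreducible module of $GL_{a+1}$ or $GL_a$, and $GL_a$ acts diagonally.

For $k=-1$ and $m\ge3$, the coefficient is 1 if $\gamma_1\ge0\ge\gamma_m$ and 0 otherwise, in agreement with [KW2]. The same group $GL_a$ appears in the closely related semisimplification of quantum tilting modules in type $A$ [BEEO].

**7.2. Type $E_8$.** The nonadmissible levels at which $L_k(E_8)$ is quasi-lisse are those with $p=6$ or $9\le p\le29$ [ADS]. For these, $R_0/p$ is generated by the roots of height $p$. The group $L$ is the Levi factor of the Jacobson–Morozov parabolic of a distinguished $e$. Taking this parabolic as $P$ gives $K\cong\pi_0(G_e)$.

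| $p$ | $R_0$ | $e$ | $K$ |
|---|---|---|---|
| 24–29 | $A_1$ | $E_8(a_1)$ | $1$ |
| 20–23 | $A_1^2$ | $E_8(a_2)$ | $1$ |
| 18, 19 | $A_1^3$ | $E_8(a_3)$ | $S_2$ |
| 15–17 | $A_1^4$ | $E_8(a_4)$ | $S_2$ |
| 14 | $A_2A_1^2$ | $E_8(b_4)$ | $S_2$ |
| 12, 13 | $A_2A_1^3$ | $E_8(a_5)$ | $S_2$ |
| 10, 11 | $A_2^2A_1^2$ | $E_8(a_6)$ | $S_3$ |
| 9 | $A_3A_2A_1$ | $E_8(b_6)$ | $S_3$ |
| 6 | $A_4A_3$ | $E_8(a_7)$ | $S_5$ |

The coefficient of $E(\mu)$ is the dimension of the $K$-invariants in the irreducible $L$-module of highest weight $\mu-\rho$. The first row is the case treated in [BKK]. In the second row, which includes $k=-7,\dots,-10$, let $\alpha',\alpha''$ be the two roots of height $p$. Then
$$
\operatorname{ch}L_k(E_8)=\frac14\sum_{\gamma\in\mathbb Z\Phi}\big((\gamma,\alpha')+1\big)\big((\gamma,\alpha'')+1\big)\,E(\rho+p\gamma).
$$

**7.3. A family with $e_0\ne0$.** Let $\mathfrak g=\mathfrak{so}_{2r+1}$ with $r\ge2$, and let $1/\kappa$ be an odd positive integer. Then $R=C_r$, $R_0=D_r$, the nilpotent $e_0$ is minimal, and $F=Sp_{2r-2}$.

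Here $\chi_\mu\Delta_{C_{r-1}}$ equals $\Delta_{B_{r-1}}$ times the restriction to $Spin_{2r-1}$ of the $Spin_{2r}$-character of highest weight $\mu-\rho_0$. So the integral in Theorem A is the multiplicity of the spin module in this restriction. The classical branching rule gives
$$\operatorname{ch}L_k(\mathfrak{so}_{2r+1})=\sum_{j\ge0}(-1)^j\operatorname{ch}V^k(j\varpi_1).$$

**7.4. A check in type $G_2$.** At $k=-2$ we have $L=GL_2$ and $K=S_3$, acting by its reflection representation. With $\theta$ the highest root and $\alpha_2$ the long simple root,
$$
\operatorname{ch}L_{-2}(G_2)=\sum_{a\ge b}\dim\big(\operatorname{Sym}^{a-b}\mathbb C^2\otimes{\det}^b\big)^{S_3}\,E(\rho+2a\theta+2b\alpha_2).
$$
The first correction to $\operatorname{ch}V^{-2}(0)$ is $-\operatorname{ch}V^{-2}(4\varpi_1)$, in conformal weight 6. This matches the singular vector found in [ADFLM]. Our formula differs from the one in the introduction of [KS], which as printed does not give the highest weight multiplicity one. No computation from [KS] is used above.

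## References

[ADFLM] T. Arakawa, X. Dai, J. Fasquel, B. Li, A. Moreau, *On some simple orbifold affine VOAs at non-admissible level arising from rank one 4D SCFTs*, Comm. Math. Phys. (2025).

[ADS] D. Adamović, X. Dai, K. Sun, *Classification of quasi-lisse simple affine vertex algebras*, arXiv:2611.12723.

[B] R. Bezrukavnikov, *Perverse sheaves on affine flags and nilpotent cone of the Langlands dual group*, Israel J. Math. 170 (2009); arXiv:math/0201256.

[BEEO] J. Brundan, I. Entova-Aizenbud, P. Etingof, V. Ostrik, *Semisimplification of the category of tilting modules for $GL_n$*, Adv. Math. 375 (2020).

[BKK] R. Bezrukavnikov, V. Kac, V. Krylov, *Subregular nilpotent orbits and explicit character formulas for modules over affine Lie algebras*, arXiv:2209.08865.

[CM] D. Collingwood, W. McGovern, *Nilpotent Orbits in Semisimple Lie Algebras*, Van Nostrand Reinhold, 1993.

[GK] M. Gorelik, V. Kac, *On simplicity of vacuum modules*, Adv. Math. 211 (2007).

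[J] S. Jin, *Subregular affine cells and the level $-1$ vertex algebra of type $D$*, arXiv:2608.11997.

[JSW] C. Jiang, J. Song, T. Wu, *Maximal ideals of universal affine vertex algebras*, arXiv:2612.10317.

[KS] V. Krylov, K. Suzuki, *Affine Kazhdan–Lusztig polynomials on the subregular cell in non simply-laced Lie algebras*, with an appendix joint with R. Bezrukavnikov, arXiv:2401.06605.

[KT] M. Kashiwara, T. Tanisaki, *Characters of irreducible modules with non-critical highest weights over affine Lie algebras*, arXiv:math/9903123.

[KW1] V. Kac, M. Wakimoto, *Modular invariant representations of infinite-dimensional Lie algebras and superalgebras*, Proc. Natl. Acad. Sci. USA 85 (1988).

[KW2] V. Kac, M. Wakimoto, *On characters of irreducible highest weight modules of negative integer level over affine Lie algebras*, in *Lie Groups, Geometry, and Representation Theory*, Birkhäuser, 2018.

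[L1] G. Lusztig, *Cells in affine Weyl groups IV*, J. Fac. Sci. Univ. Tokyo 36 (1989).

[L2] G. Lusztig, *Hecke Algebras with Unequal Parameters*, CRM Monograph Series 18, 2003.

[Lo] I. Losev, *Finite-dimensional representations of W-algebras*, Duke Math. J. 159 (2011).

[LS] G. Lusztig, N. Spaltenstein, *Induced unipotent classes*, J. London Math. Soc. 19 (1979).

[LX] G. Lusztig, N. Xi, *Canonical left cells in affine Weyl groups*, Adv. Math. 72 (1988).

[O] V. Ostrik, *On the equivariant K-theory of the nilpotent cone*, Represent. Theory 4 (2000).

[S] E. Sommers, *Lusztig's canonical quotient and generalized duality*, J. Algebra 243 (2001).

[SYZ] P. Shan, W. Yan, Q. Zhao, *Affine vertex algebras and an affine analog of Barbasch–Vogan's construction*, arXiv:2608.00428.
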